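# The sharp weighted bound for Calderón–Zygmund operators without doubling, on the optimal class of weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $A_2$ theorem for Calderón–Zygmund operators with respect to non-doubling measures. The bound is linear in a characteristic that is dominated by $[w]_{A_2}$. For measures of polynomial growth, this characteristic is finite exactly when all Calderón–Zygmund operators are bounded on $L^2(w)$. For such measures we also show that every Calderón–Zygmund operator is pointwise dominated by Calderón–Zygmund operators with positive kernel. Finally, classical pointwise sparse domination, on finitely many dyadic grids independent of the measure, holds without doubling.

## 1. Introduction

### 1.1 Setting

Let $(X,d)$ be a geometrically doubling metric space. Balls are open. Let $\mu$ be an upper doubling Borel measure [H1]: there is a positive function $\lambda(x,r)$, nondecreasing in $r$, with
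$$\mu(B(x,r))\le\lambda(x,r),\qquad \lambda(x,2r)\le C\lambda(x,r),\qquad \lambda(x,r)\le C\lambda(y,r)\ \text{ if } d(x,y)\le r .$$
The main example is *polynomial growth*, $\lambda(x,r)=r^n$, on $X=\mathbb R^m$.

Let $K$ be a measurable kernel with
$$|K(x,y)|\le \frac{C_K}{\lambda(x,d(x,y))},\qquad |K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le \frac{\omega\big(d(x,x')/d(x,y)\big)}{\lambda(x,d(x,y))}. \tag{1}$$
The second estimate is required for $d(x,x')<d(x,y)/2$, and $\omega$ is nondecreasing with $\sum_{j\ge0}\omega(2^{-j})<\infty$. For $f\in L^1(\mu)$ put
$$T_uf(x)=\int_{d(x,y)>u}K(x,y)f(y)\,d\mu(y),\qquad T_*f=\sup_{u>0}|T_uf|.$$
We call $T$ a *Calderón–Zygmund operator* (CZO) if the $T_u$ are uniformly bounded on $L^2(\mu)$ and
$$\mu\{T_*f>t\}\le Ct^{-1}\|f\|_{L^1(\mu)}. \tag{2}$$
Estimate (2) is a known consequence of the $L^2$ bound. See [NTV] for polynomial growth, [HLYY] for non-atomic upper doubling measures, and [VZ, §2] for Dini kernels. Our proofs use only (1) and (2).

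A weight is a measurable function with $0<w<\infty$ a.e. We identify $w$ with $w\,d\mu$. For $1<p<\infty$, $\sigma=w^{1-p'}$ and $t\ge1$, put
$$[w]_{A_p^t}=\sup_{B:\ \mu(B)>0}\frac{w(B)\,\sigma(B)^{p-1}}{\mu(tB)^p}.$$
For $t=1$ this is the Muckenhoupt characteristic $[w]_{A_p}$. For $t>1$ it is smaller (compare [Ko]).

### 1.2 Previous results

For Lebesgue measure, Hytönen [H2] proved $\|T\|_{L^2(w)}\le C[w]_{A_2}$. Pointwise sparse domination is due to Conde-Alonso–Rey, Lerner–Nazarov and Lacey [CR, LN, La]. Without doubling, the following was known.

* Orobitg and Pérez [OP] showed that $A_p$ suffices for boundedness. Tolsa [To] characterized, qualitatively, the class $Z_p$ of weights for which all CZOs are bounded. It is strictly larger than $A_p$, and its weights need not satisfy a reverse Hölder inequality. Both results concern polynomial growth in $\mathbb R^m$.
* Conde-Alonso and Parcet [CP] proved a quadratic $A_2$ bound. They record that a linear bound had been announced but not proved.
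* Volberg and Zorin-Kranich [VZ] dominated $T_*$ by modified sparse operators on David–Mattila cells. Their bound is linear in a different characteristic, which has the measure of a cell in its denominator.
* Villarroya's preprint [Vi] states a bilinear sparse bound for Hölder kernels and polynomial growth in $\mathbb R^m$. A bound of that type gives the linear estimate for $T$ and the cube version of $A_2$ in that setting. We do not use it. The later survey [BC] still describes non-homogeneous sparse domination as an outstanding question.
* Conde Alonso, Pipher and Wagner [CPW] showed that classical sparse domination and the sufficiency of $A_2$ both fail for non-doubling Haar shifts. They point out that the available estimates for CZOs seem far from tight, and they note the gap between $A_2$ and $Z_2$.

Classical sparse operators cannot close that gap, since their uniform boundedness forces a dyadic $A_p$ condition.

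### 1.3 New results

By [HK], there are dyadic systems $\mathcal D^1,\dots,\mathcal D^J$ and scales $\ell_j=\ell_0\delta^j$ ($j\in\mathbb Z$, $0<\delta\le\frac12$), depending only on $(X,d)$, with these properties:

* **(D1)** Generation $j$ of each system is a countable partition of $X$ into nonempty Borel sets ("cubes") of diameter less than $\ell_j$. It refines generation $j-1$. We write $\ell(Q)=\ell_j$.
* **(D2)** A ball of radius $t\ell_j$ meets at most $C_t$ cubes of generation $j$.
* **(D3)** Every ball of radius $r$ lies in a cube $R$ of some system with $\ell(R)\le C_*r$.

In $\mathbb R^m$ one can take the usual $3^m$ shifted grids. A cube remembers its generation. Within one system, $Q\le R$ means $Q\subset R$ and $\ell(Q)\le\ell(R)$, and $Q<R$ means in addition $\ell(Q)<\ell(R)$.

Let $\mathcal D=\mathcal D^1$ and $\beta=\max(3,2C_*)$. For $Q\in\mathcal D$ fix $z_Q\in Q$ and put
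$$r(Q)=\beta\ell(Q),\qquad B_Q=B(z_Q,r(Q)),\qquad \lambda_Q=\lambda(z_Q,r(Q)),\qquad \theta(Q)=\frac{\mu(B_Q)}{\lambda_Q}\le1 .$$
For $W\in\mathcal D$ define the *band* below $W$ and its averaging operator:
$$\mathcal B(W)=\Big\{Q\le W:\sum_{Q<R\le W}\theta(R)<1\Big\},\qquad S_Wg=\sum_{Q\in\mathcal B(W)}\frac{\mathbf 1_{2B_Q}}{\lambda_Q}\int_{2B_Q}g\,d\mu .$$
Our characteristic is
$$[w]_{Z_p}=\max\Big(1,\ \sup_{W\in\mathcal D}\|S_W\|^p_{L^p(w)\to L^p(w)}\Big).$$
Muckenhoupt's characteristic has the same form, with averages over single balls in place of $S_W$.

Constants $C$ depend only on the structural constants above, on those in (1) and (2), and on $p$.

**Theorem A (sharp weighted bound).** For every CZO, every $1<p<\infty$ and every weight $w$,
$$\|T_*f\|_{L^p(w)}\le C\,[w]_{Z_p}^{\max(1,\frac1{p-1})}\|f\|_{L^p(w)},\qquad f\in L^1(\mu).$$
Moreover $[w]_{Z_p}\le C_t\max(1,[w]_{A_p^t})$ for every $t\ge1$. In particular,
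$$\|T_*\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2}.$$
The last bound holds whether $A_2$ is defined by all balls, by balls centred on $\operatorname{supp}\mu$, or by cubes in $\mathbb R^m$.

The exponent is optimal already for Lebesgue measure [Bu]. The next theorem shows that the class of weights is also optimal.

Let $\mathcal P$ be the set of integral operators with $L^2(\mu)$ norm at most $1$ whose kernel is symmetric, nonnegative, and satisfies (1) with $C_K=1$ and $\omega(t)=t$.

**Theorem B (domination by positive CZOs).** Let $\lambda(x,r)=r^n$.

1. If $T$ is a CZO and $f\in L^1(\mu)$ vanishes outside a bounded set $Y$, then there is $P\in\mathcal P$ with $T_*f\le C\,P|f|$ on $Y$.
2. We have $[w]_{Z_p}^{1/p}\le C\big(1+\sup_{P\in\mathcal P}\|P\|_{L^p(w)\to L^p(w)}\big)$. All CZOs are bounded on $L^p(w)$ if and only if $[w]_{Z_p}<\infty$.

The dominating operators in part 1 are themselves CZOs. So a strong or weak type inequality, with one weight or two, holds uniformly for all normalized CZOs if and only if it holds uniformly on $\mathcal P$.

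A family $\mathcal S$ is *sparse* if there are disjoint sets $E_R\subset R$, $R\in\mathcal S$, with $\mu(E_R)\ge\frac12\mu(R)$.

**Theorem C (classical sparse domination).** Let $\mu$ be any upper doubling measure and $T$ a CZO. If $f\in L^1(\mu)$ vanishes outside a bounded set $Y$, then there are sparse families $\mathcal S_i\subset\mathcal D^i$ with
$$T_*f\le C\sum_{i=1}^J\sum_{R\in\mathcal S_i}\Big(\frac1{\mu(R)}\int_R|f|\,d\mu\Big)\mathbf 1_R\qquad\text{on }Y .$$

Thus CZOs do not share the failures found for Haar shifts in [CPW]. We do not prove or need a representation of CZOs by shifts.

### 1.4 The main proposition

Put $Q^\circ=B(z_Q,2\ell(Q))$ and
$$T_{[a,b]}f=\sup\{|T_uf-T_vf|:\ a\le u\le v\le b,\ u>0\}.$$
Clearly $T_{[a,c]}f\le T_{[a,b]}f+T_{[b,c]}f$. All three theorems follow from one statement.

**Proposition D.** Let $f\in L^1(\mu)$ and $j\in\mathbb Z$, and write $I_Q=\int_{Q^\circ}|f|\,d\mu$. There is a family $\mathcal F\subset\mathcal D$ of cubes with $\ell(Q)\le\ell_j$ such that
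$$T_{[0,\ell_j]}f\le C\sum_{Q\in\mathcal F}\frac{I_Q}{\lambda_Q}\mathbf 1_Q\qquad\text{everywhere}. \tag{3}$$
Moreover, for all $1<p<\infty$ and all weights $w$, the operator $P_{\mathcal F}g=\sum_{Q\in\mathcal F}\lambda_Q^{-1}\mathbf 1_{B_Q}\int_{B_Q}g\,d\mu$ satisfies
$$\|P_{\mathcal F}\|_{L^p(w)\to L^p(w)}\le C[w]_{Z_p}^{\max(1,\frac1{p-1})}. \tag{4}$$

Stopping on a maximal truncation comes from Lacey and Lerner [La, Le]. Measuring scales by accumulated density, averaging over the resulting bands, and regularizing radii by a Lipschitz envelope come from Tolsa [To].

Two further devices drive the proof. First, exceptional sets are averaged over a whole band, and each stopping generation is a single global Whitney family. This controls enlarged cubes without doubling. Second, the weighted estimate absorbs the balls on which the $A_p$ product is large, so it needs no $A_p$ condition.

## 2. Two lemmas

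Note that $Q\le R$ implies $tB_Q\subset tB_R$ for all $t\ge1$.

**Lemma 1.** For $t\ge1$ and $W\in\mathcal D$,
$$\sum_{Q\in\mathcal B(W)}\frac{\mu(tB_Q)}{\lambda_Q}\mathbf 1_{tB_Q}\le C_t\mathbf 1_{tB_W}.$$

*Proof.* Fix $x$ and a finite collection of cubes $Q\in\mathcal B(W)$ with $x\in tB_Q$. Let $Q_0$ be one with least $\ell(Q_0)$. Fix an integer $\nu\geq1$ with $5t\delta^\nu\le1$. To each $Q$ in the collection assign the ancestor $R$ of $Q_0$ with $\ell(R)=\delta^{-\nu}\ell(Q)$.

For $y\in tB_Q$ we have $d(y,z_R)<3t\,r(Q)+\ell(R)<r(R)$. So $tB_Q\subset B_R$ and $\lambda_R\le C_t\lambda_Q$. Hence $\mu(tB_Q)/\lambda_Q\le C_t\theta(R)$.

By (D2), each $R$ is assigned at most $C_t$ times. The cubes with $Q_0<R\le W$ have $\sum\theta(R)<1$. At most $\nu$ other cubes $R$ occur, and each has $\theta(R)\le1$. ∎

Put $\kappa=32\beta/\delta$ and
$$\mathcal Mg(z)=\sup\{|T_ug(x)|:\ u>0,\ d(x,z)<\kappa u\}.$$

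**Lemma 2.** The sets $\{\mathcal Mg>t\}$ are open, and $\mu\{\mathcal Mg>t\}\le Ct^{-1}\|g\|_{L^1(\mu)}$.

*Proof.* These sets are unions of open balls. Let $M_\lambda g(z)=\sup_r\lambda(z,r)^{-1}\int_{B(z,r)}|g|\,d\mu$. This operator is of weak type $(1,1)$ by the $5r$ covering lemma, because $\mu(B(z,5r))\le C\lambda(z,r)$.

If $d(x,z)<\kappa u$, then (1) and a sum over dyadic annuli give
$$|T_ug(x)-T_{3\kappa u}g(z)|\le\int_{d(z,y)>3\kappa u}|K(x,y)-K(z,y)||g(y)|\,d\mu(y)+\frac{C_K}{\lambda(x,u)}\int_{B(z,4\kappa u)}|g|\,d\mu\le CM_\lambda g(z).$$
So $\mathcal Mg\le T_*g+CM_\lambda g$, and (2) finishes the proof. ∎

## 3. The stopping construction

Fix $f$ and $j$. A large constant $L$ will be chosen in Lemma 3. Until then, constants $C$ do not depend on $L$.

**Exceptional sets.** If $\mu(B_Q)>0$, put
$$O_Q=\{\mathcal M(f\mathbf 1_{Q^\circ})>L\,I_Q/\mu(B_Q)\}.$$
Otherwise put $O_Q=\emptyset$. By Lemma 2, $O_Q$ is open and $\mu(O_Q)\le CL^{-1}\mu(B_Q)$. For $W\in\mathcal D$ define the open set
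$$\Gamma_W=\Big\{z\in B_W:\ \sum_{Q\in\mathcal B(W)}\theta(Q)\mathbf 1_{O_Q}(z)>\tfrac12\Big\}.$$
Chebyshev's inequality and the integral of Lemma 1 give
$$\mu(\Gamma_W)\le CL^{-1}\sum_{Q\in\mathcal B(W)}\theta(Q)\mu(B_Q)\le CL^{-1}\mu(B_W). \tag{5}$$

**Terminal cubes.** Call $V\in\mathcal B(W)$ *terminal* if $\sum_{V\le R\le W}\theta(R)\ge1$. For $x\in W$ there are two possibilities. Either all cubes $Q\le W$ containing $x$ belong to $\mathcal B(W)$, or $x$ lies in a terminal cube $V$. In the second case the cubes of $\mathcal B(W)$ containing $x$ are exactly the $R$ with $V\le R\le W$.

**Whitney families.** Let $\rho\ge0$ be bounded and $1$-Lipschitz. Let $\mathcal W(\rho)$ consist of the maximal $W\in\mathcal D$ with $20r(W)\le\inf_W\rho$. These cubes partition $\{\rho>0\}$. The Lipschitz condition and maximality give
$$10\,r(W)\le\rho\le30\,\delta^{-1}r(W)\qquad\text{on }9B_W. \tag{6}$$
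By (6) and (D2), the balls $9B_W$, $W\in\mathcal W(\rho)$, lie in $\{\rho>0\}$ and have bounded overlap.

**The generations.** We define functions $\rho_k$ and write $\mathcal W_k=\mathcal W(\rho_k)$ and $\Omega_k=\{\rho_k>0\}$. Start with $\rho_0\equiv20\beta\ell_j$, so that $\mathcal W_0$ is generation $j$ of $\mathcal D$. Given $\rho_k$, put $\Gamma^k=\bigcup_{W\in\mathcal W_k}\Gamma_W$ and
$$\rho_{k+1}(x)=\min\Big\{\operatorname{dist}(x,X\setminus\Gamma^k),\ \sup_V\big(\tfrac\delta2\ell(V)-\operatorname{dist}(x,V)\big)_+\Big\}. \tag{7}$$
The supremum runs over the terminal cubes of all bands $\mathcal B(W)$, $W\in\mathcal W_k$. An empty supremum is $0$, and the distance to the empty set is $\infty$.

The function $\rho_{k+1}$ is bounded and $1$-Lipschitz, and $\Omega_{k+1}\subset\Gamma^k$. If the term of a cube $V\in\mathcal B(W)$ is positive at $x$, then $x\in B_W$, so $\rho_k(x)\ge30\ell(V)$ by (6). Therefore
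$$\rho_{k+1}\le\tfrac{\delta}{60}\rho_k,\qquad \Omega_{k+1}\subset\Omega_k. \tag{8}$$

For $W\in\mathcal W_k$ define
$$\mathcal B'(W)=\{Q\in\mathcal B(W):\ \text{there is no }U\in\mathcal W_{k+1}\text{ with }Q\le U\},$$
$$E_W=B_W\setminus\Omega_{k+2},\qquad \mathcal R(W)=\{R\in\mathcal B(W):\ \mu(B_R\cap E_W)\ge\tfrac12\mu(B_R)>0\}.$$
Finally put
$$\mathcal W=\bigcup_{k\ge0}\mathcal W_k,\qquad \mathcal F=\bigcup_{W\in\mathcal W}\mathcal B'(W).$$
Since $E_W\subset\Omega_k\setminus\Omega_{k+2}$ for $W\in\mathcal W_k$, the sets $E_W$, $W\in\mathcal W$, have bounded overlap.

**Lemma 3.** If $L$ is large enough, the following hold.

**(a)** If $W\in\mathcal W_k$, $U\in\mathcal W_l$, $l>k$ and $9B_U\cap9B_W\ne\emptyset$, then $r(U)\le r(W)/20$. In particular, the families $\mathcal W_k$ are disjoint, the families $\mathcal B'(W)$ are disjoint, and $W\in\mathcal B'(W)$.

**(b)** If $W\in\mathcal W_k$, $Q\in\mathcal B'(W)$, and $U\in\mathcal W_{k+2}$ meets $B_Q$, then $9B_U\subset2B_Q$.

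**(c)** To each $U\in\mathcal W_{k+1}$ one can assign $\pi U\in\mathcal W_k$ so that
$$\sum_{R\in\mathcal R(\pi U):\ 9B_U\subset B_R}\theta(R)\ge\tfrac12 .$$
In particular $9B_U\subset B_{\pi U}$.

*Proof.* (a) At a common point, (6) and (8) give $10r(U)\le\rho_l\le\frac\delta{60}\rho_k\le r(W)/2$.

(b) Since $\inf_Q\rho_{k+1}<20r(Q)$, we have $\rho_{k+1}\le22r(Q)$ on $B_Q$. At a point of $U\cap B_Q$, (8) gives $20r(U)\le\rho_{k+2}\le r(Q)$. The inclusion follows.

(c) By (7), there are $W\in\mathcal W_k$ and a terminal $V\in\mathcal B(W)$ with
$$\tfrac\delta2\ell(V)-\operatorname{dist}(z_U,V)>\tfrac12\rho_{k+1}(z_U)\ge10\,r(U).$$
Put $\pi U=W$. Then $9B_U\subset B_V$ and $\rho_{k+1}(z_U)\le\ell(V)$.

Let $V\le R\le W$. Since $z_U\in B_R$, we have $\rho_{k+1}\le3r(R)$ on $B_R$. By (6), every $U'\in\mathcal W_{k+1}$ for which $B_{U'}$ meets $B_R$ has $r(U')\le\frac3{10}r(R)$, and so $B_{U'}\subset2B_R$. Now $\Omega_{k+2}\subset\Gamma^{k+1}$. Summing (5) over these $U'$ and using bounded overlap, we get
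$$\mu(B_R\cap\Omega_{k+2})\le CL^{-1}\mu(2B_R).$$
Lemma 1 at the point $z_V$ then gives
$$\sum_{V\le R\le W}\frac{\mu(B_R\cap\Omega_{k+2})}{\lambda_R}\le CL^{-1}\le\frac14,$$
where we now fix $L$ large enough.

If such an $R$ is not in $\mathcal R(W)$, then $\theta(R)\le2\mu(B_R\cap\Omega_{k+2})/\lambda_R$. So these cubes contribute at most $\frac12$ to the sum $\sum_{V\le R\le W}\theta(R)$, which is at least $1$. ∎

## 4. Proof of the pointwise bound (3)

The size estimate in (1) gives, for $x\in Q$ and $0<c<1$,
$$T_{[c\ell(Q),\ell(Q)]}f(x)\le C_c\,I_Q/\lambda_Q. \tag{9}$$

Fix $x$. Let $s_k=\ell(W)$ if $x\in W\in\mathcal W_k$, and let $s_k=0$ if $x\notin\Omega_k$. Then $s_0=\ell_j$, and $s_k$ decreases to $0$ by Lemma 3(a). By subadditivity it suffices to prove, when $x\in W\in\mathcal W_k$, that
$$T_{[s_{k+1},s_k]}f(x)\le C\Sigma,\qquad \Sigma:=\sum_{Q\in\mathcal B'(W),\ Q\ni x}\frac{I_Q}{\lambda_Q}. \tag{10}$$
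The cubes in $\Sigma$ are the cubes of $\mathcal B(W)$ that contain $x$ and have $\ell(Q)>s_{k+1}$.

If every $Q\le W$ with $x\in Q$ and $\ell(Q)>s_{k+1}$ belongs to $\mathcal B(W)$, then (10) follows by summing (9) with $c=\delta$.

Otherwise $x$ lies in a terminal $V\in\mathcal B(W)$ with $\ell(V)>s_{k+1}$, and $\Sigma=\sum_{V\le R\le W}I_R/\lambda_R$. With $c=\delta^2/(64\beta)$, estimate (9) gives
$$T_{[c\ell(V),s_k]}f(x)\le C\Sigma. \tag{11}$$
So we may assume $s_{k+1}<c\ell(V)$. By (6), or trivially if $s_{k+1}=0$,
$$\rho_{k+1}(x)\le30\beta\delta^{-1}s_{k+1}<\tfrac\delta2\ell(V).$$
Since $x\in V$, the minimum in (7) is attained by its first term. Hence there is $z\notin\Gamma^k$ with
$$d(x,z)\le31\beta\delta^{-1}s_{k+1}<\ell(V).$$
If $s_{k+1}=0$, take $z=x$, which is allowed because $\Gamma^k$ is open.

Now $z\in B_W\setminus\Gamma_W$. So the cubes $R$ with $V\le R\le W$, $\theta(R)>0$ and $z\notin O_R$ satisfy $\sum\theta(R)\ge\frac12$. Choose one that minimizes $I_R/\mu(B_R)$. Since $I_R/\lambda_R=\theta(R)I_R/\mu(B_R)$, it satisfies $I_R/\mu(B_R)\le2\Sigma$.

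Let $s_{k+1}\le u\le v\le\ell(R)$ with $u>0$. Then $d(x,z)<\kappa u$, and $T_uf(x)-T_vf(x)$ depends only on $f\mathbf 1_{R^\circ}$. Therefore
$$|T_uf(x)-T_vf(x)|\le2\mathcal M(f\mathbf 1_{R^\circ})(z)\le\frac{2LI_R}{\mu(B_R)}\le4L\Sigma .$$
Together with (11), this proves (10), and hence (3). ∎

## 5. Proof of the weighted bound (4)

Let $N=[w]_{Z_p}^{1/p}\ge1$ and $q=\max(p,p')$. We may assume $N<\infty$. We must show that the norm of $P_{\mathcal F}$ is at most $CN^q$.

The top term of $S_W$ gives $\sigma(2B_W)^{1/p'}w(2B_W)^{1/p}\le N\lambda_W$, so $w$ and $\sigma$ are finite on balls. By duality and symmetry, $S_W$ has norm at most $N$ on $L^{p'}(\sigma)$, and
$$\int S_W(\varphi\sigma)\,\psi\,dw\le N\|\varphi\|_{L^p(\sigma)}\|\psi\|_{L^{p'}(w)}\qquad(\varphi,\psi\ge0). \tag{12}$$
Put $h(E)=\sigma(E)^{1/p}w(E)^{1/p'}$.

### Step 1. Passing from one generation to the next

**Lemma 4.** For every $W\in\mathcal W$,
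$$\sum_{\pi U=W}w(2B_U)\le CN^pw(E_W),\qquad \sum_{\pi U=W}\sigma(2B_U)\le CN^{p'}\sigma(E_W), \tag{13}$$
$$\sum_{\pi U=W}h(2B_U)\le\tfrac12h(2B_W)+CN^{q-1}h(E_W). \tag{14}$$

*Proof.* By Lemma 3(c), $S_W\mathbf 1_{E_W}\ge\frac14$ on $2B_U$ whenever $\pi U=W$. These balls have bounded overlap. So (13) follows from the bounds for $S_W$ on $L^p(w)$ and $L^{p'}(\sigma)$.

Lemma 3(c), Hölder's inequality and bounded overlap give
$$\sum_{\pi U=W}h(2B_U)\le2\sum_{R\in\mathcal R(W)}\theta(R)\sum_{\pi U=W,\ 2B_U\subset B_R}h(2B_U)\le C_0\sum_{R\in\mathcal R(W)}\theta(R)h(B_R).$$
Call $R$ *large* if $\sigma(B_R)^{1/p'}w(B_R)^{1/p}>2C_0N\mu(B_R)$. By (12),
$$C_0\sum_{R\text{ large}}\theta(R)h(B_R)\le\frac1{2N}\sum_{R\in\mathcal B(W)}\frac{\sigma(B_R)w(B_R)}{\lambda_R}\le\frac1{2N}\int_{B_W}S_W(\sigma\mathbf 1_{B_W})\,dw\le\tfrac12h(B_W).$$

For the other $R\in\mathcal R(W)$ we use the computation of [CMP, Mo]. Put $E=B_R\cap E_W$, $a=\sigma(B_R)/\sigma(E)\ge1$ and $b=w(B_R)/w(E)\ge1$. By Hölder's inequality,
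$$\mu(B_R)\le2\mu(E)\le2\sigma(E)^{1/p'}w(E)^{1/p}.$$
Since $R$ is not large, $a^{1/p'}b^{1/p}\le4C_0N$. As $q-1=\max(p/p',p'/p)$,
$$\frac{h(B_R)}{h(E)}=a^{1/p}b^{1/p'}\le\big(a^{1/p'}b^{1/p}\big)^{q-1}\le CN^{q-1}.$$
Finally, $\sum_R\theta(R)h(B_R\cap E_W)\le Ch(E_W)$ by Hölder's inequality and Lemma 1. This proves (14). ∎

### Step 2. Maximal averages

Fix bounded $\varphi,\psi\ge0$ with $\|\varphi\|_{L^p(\sigma)}=\|\psi\|_{L^{p'}(w)}=1$. By duality and monotone convergence, it suffices to prove
$$\Lambda:=\sum_{W\in\mathcal W}\sum_{Q\in\mathcal B'(W)}\frac1{\lambda_Q}\int_{B_Q}\varphi\,d\sigma\int_{B_Q}\psi\,dw\le CN^q. \tag{15}$$

For $U\in\mathcal W$ define, with the convention $0/0=0$,
$$a_U=\frac1{\sigma(9B_U)}\int_U\varphi\,d\sigma,\qquad \Phi=\sup_{U\in\mathcal W}a_U\mathbf 1_{3B_U},\qquad F_U=\inf_{3B_U}\Phi .$$
The map $\varphi\mapsto\Phi$ has norm at most $1$ on $L^\infty(\sigma)$. It is also of weak type $(1,1)$ for $\sigma$ with constant $1$, by Vitali's lemma applied to finite families of the balls $3B_U$. Hence $\|\Phi\|_{L^p(\sigma)}\le C$. Bounded overlap of the sets $E_W$ gives
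$$\sum_{W}F_W^p\,\sigma(E_W)\le C. \tag{16}$$

Put $F'_U=F_U-F_{\pi U}$, where $F_{\pi U}:=0$ for $U\in\mathcal W_0$. By Lemma 3(c), $F_U'\ge0$. We claim that
$$\sum_U(F_U')^p\,\sigma(2B_U)\le C,\qquad \sum_UF_U^p\,\sigma(2B_U)\le CN^{p'}. \tag{17}$$

Suppose $x\in2B_U\cap2B_{U'}$, where $U\in\mathcal W_k$, $U'\in\mathcal W_l$ and $l\ge k+2$. Then $x\in B_{\pi U'}$, and Lemma 3(a) gives $3B_{\pi U'}\subset3B_U$. So $F_U\le F_{\pi U'}$.

Each generation has boundedly many $U$ with $x\in2B_U$. It follows that the intervals $(F_{\pi U},F_U]$ with $x\in2B_U$ have bounded overlap. They all lie in $(0,\Phi(x)]$. Thus $\sum_UF'_U\mathbf 1_{2B_U}\le C\Phi$, which gives the first bound in (17).

For the second, use $F_U^p\le C(F_U')^p+CF_{\pi U}^p$, then (13) and (16).

Define $G_U$ and $G'_U$ in the same way from $(\psi,w,p')$. Then
$$\sum_WG_W^{p'}w(E_W)\le C,\qquad\sum_U(G_U')^{p'}w(2B_U)\le C,\qquad\sum_UG_U^{p'}w(2B_U)\le CN^p. \tag{18}$$

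### Step 3. Absorption

Let $H=\sum_{U\in\mathcal W}F_UG_U\,h(2B_U)$. It is finite by (17), (18) and Hölder's inequality. We have
$$F_UG_U\le F_{\pi U}G_{\pi U}+F_U'G_U+F_UG_U'.$$
Apply (14) to the first term, and Hölder's inequality with (17) and (18) to the other two. This gives
$$H\le\tfrac12H+CN^{q-1}\sum_WF_WG_Wh(E_W)+CN^{p/p'}+CN^{p'/p}.$$
The remaining sum is at most $C$, by (16) and (18). Hence
$$H\le CN^{q-1}. \tag{19}$$

### Step 4. Reducing $\Lambda$ to $H$

For $W\in\mathcal W_k$ let $\mathcal U(W)$ be the set of $U\in\mathcal W_{k+2}$ that meet $B_W$. By Lemma 3(b) with $Q=W$, these satisfy $9B_U\subset2B_W$. In particular, each $U$ belongs to boundedly many families $\mathcal U(W)$. Put
$$\varphi_W=\varphi\mathbf 1_{E_W}+\sum_{U\in\mathcal U(W)}a_U\mathbf 1_{9B_U}.$$
For $Q\in\mathcal B'(W)$, Lemma 3(b) gives
$$\int_{B_Q}\varphi\,d\sigma\le\int_{B_Q\cap E_W}\varphi\,d\sigma+\sum_{U\in\mathcal U(W),\ U\cap B_Q\ne\emptyset}a_U\,\sigma(9B_U)\le\int_{2B_Q}\varphi_W\,d\sigma .$$
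Define $\psi_W$ likewise. By (12),
$$\Lambda\le N\sum_{W}\|\varphi_W\|_{L^p(\sigma)}\|\psi_W\|_{L^{p'}(w)}. \tag{20}$$

Split $\mathcal U(W)$ according to whether $a_U\le2F_W$. Bounded overlap of the balls $9B_U\subset2B_W$ gives
$$\|\varphi_W\|_{L^p(\sigma)}\le CF_W\,\sigma(2B_W)^{1/p}+C\Delta_W,$$
where
$$\Delta_W^p=\int_{E_W}\varphi^p\,d\sigma+\sum_{U\in\mathcal U(W),\ a_U>2F_W}a_U^{p-1}\int_U\varphi\,d\sigma .$$

We claim that $\sum_W\Delta_W^p\le C$. Call $U\in\mathcal W_{k+2}$ *principal* if $U\in\mathcal U(W)$ and $a_U>2F_W$ for some $W\in\mathcal W_k$.

Suppose $x$ lies in such a $U$, and also in a cube $U_0\in\mathcal W_i$ with $i<k$. Then $x\in2B_W$, and Lemma 3(a) gives $3B_W\subset3B_{U_0}$. Hence $a_{U_0}\le F_W<a_U/2$.

So, among the principal cubes containing $x$, the value $a_U$ more than doubles whenever the generation increases by three or more. There is at most one such cube in each generation, and each has $a_U\le\Phi(x)$. Summing a geometric series gives
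$$\sum_{U\text{ principal}}a_U^{p-1}\mathbf 1_U\le C\Phi^{p-1}.$$
Therefore
$$\sum_W\Delta_W^p\le C\int\varphi^p\,d\sigma+C\int\varphi\,\Phi^{p-1}\,d\sigma\le C .$$

In the same way, $\|\psi_W\|_{L^{p'}(w)}\le CG_W\,w(2B_W)^{1/p'}+C\widetilde\Delta_W$ with $\sum_W\widetilde\Delta_W^{p'}\le C$.

Insert both bounds in (20) and expand the product. Hölder's inequality and (17)–(19) give
$$\Lambda\le CN\big(H+N^{p'/p}+N^{p/p'}+1\big)\le CN^q .$$
This is (15). The proof of Proposition D is complete. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

The functions $T_{[0,\ell_j]}f$ increase as $j\to-\infty$, and their supremum dominates $T_*f$. The right side of (3) is at most $CP_{\mathcal F}|f|$. So the first estimate follows from (4) and monotone convergence.

Now let $t\ge1$ and $\varphi,\psi\ge0$. Apply Hölder's inequality on each ball, then Hölder's inequality for sums, and then Lemma 1:
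$$\begin{aligned}\int S_W(\varphi\sigma)\psi\,dw&\le[w]_{A_p^t}^{1/p}\sum_{Q\in\mathcal B(W)}\frac{\mu(2tB_Q)}{\lambda_Q}\|\varphi\mathbf 1_{2B_Q}\|_{L^p(\sigma)}\|\psi\mathbf 1_{2B_Q}\|_{L^{p'}(w)}\\&\le C_t[w]_{A_p^t}^{1/p}\|\varphi\|_{L^p(\sigma)}\|\psi\|_{L^{p'}(w)}.\end{aligned}$$
This proves $[w]_{Z_p}\le C_t\max(1,[w]_{A_p^t})$.

Every ball $B$ of positive measure lies in a ball that is centred on $\operatorname{supp}\mu$ and contained in $3B$. In $\mathbb R^m$, it also lies in a cube contained in $2\sqrt m\,B$. So each of the listed versions of $[w]_{A_p}$ dominates some $[w]_{A_p^t}$. Each is also at least $1$. ∎

In particular $[1]_{Z_2}\le C$. So (4) gives
$$\|P_{\mathcal F}\|_{L^2(\mu)\to L^2(\mu)}\le C. \tag{21}$$

In the next two proofs, take $\mathcal F$ from Proposition D with $\ell_j\ge\operatorname{diam}Y$. Then $T_*f\le T_{[0,\ell_j]}f$ on $Y$.

### Proof of Theorem B

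Let $\mathcal A\subset\mathcal D$. For $Q\in\mathcal A$, let $\phi_Q$ be a function with $0\le\phi_Q\le\mathbf 1_{3B_Q}$ and Lipschitz constant at most $1/\ell(Q)$. Consider the kernel
$$k(x,y)=\sum_{Q\in\mathcal A}r(Q)^{-n}\phi_Q(x)\phi_Q(y).$$
Suppose $d(x,x')<d(x,y)/2$. A cube contributes to $k(x,y)$ or $k(x',y)$ only if $y\in3B_Q$ and $r(Q)\ge d(x,y)/12$. There are boundedly many such cubes in each generation. Summing geometric series gives
$$k(x,y)\le C\,d(x,y)^{-n},\qquad |k(x,y)-k(x',y)|\le C\,d(x,x')\,d(x,y)^{-n-1}.$$
So if the associated operator has $L^2(\mu)$ norm at most $C$, a fixed multiple of it lies in $\mathcal P$. The diagonal plays no role, because $\mu$ has no atoms.

For part 1, take $\mathcal A=\mathcal F$ and $\phi_Q=\min\{1,(3-d(\cdot,z_Q)/\ell(Q))_+\}$. Then $\mathbf 1_{Q^\circ}\le\phi_Q\le\mathbf 1_{B_Q}$. The $L^2$ bound follows from (21), and the domination follows from (3).

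For part 2, take $\mathcal A=\mathcal B(W)$ and $\phi_Q=\min\{1,(3-d(\cdot,z_Q)/r(Q))_+\}$. Then $\phi_Q\ge\mathbf 1_{2B_Q}$. The $L^2$ bound follows from Lemma 1 and Schur's test. So $S_W\le CP$ on nonnegative functions for some $P\in\mathcal P$, which gives the stated inequality.

If $[w]_{Z_p}<\infty$, all CZOs are bounded on $L^p(w)$ by Theorem A. If $[w]_{Z_p}=\infty$, choose $P_i\in\mathcal P$ with $L^p(w)$ norm at least $4^i$. Then $\sum_{i\ge1}2^{-i}P_i$ belongs to $\mathcal P$, and by positivity it is unbounded on $L^p(w)$. ∎

### Proof of Theorem C

By (D3) and the choice of $\beta$, for each $Q\in\mathcal F$ there is a cube $Q^*$ in one of the systems with $Q^\circ\subset Q^*\subset B_Q$. Discard cubes of measure zero, and write $\langle\cdot\rangle_R$ for the $\mu$-average over $R$. For $R\in\mathcal D^i$ put
$$\tau_R=\sum_{Q\in\mathcal F:\ Q^*=R}\frac{\mu(R)}{\lambda_Q}.$$
By (3),
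$$T_*f\le C\sum_{i=1}^J\sum_{R\in\mathcal D^i}\tau_R\langle|f|\rangle_R\mathbf 1_R\qquad\text{on }Y .$$
Testing (21) on $\mathbf 1_R$ gives a Carleson condition:
$$\sum_{R'\le R}\tau_{R'}\mu(R')\le\sum_{Q\in\mathcal F}\frac{\mu(B_Q\cap R)^2}{\lambda_Q}=\int_RP_{\mathcal F}\mathbf 1_R\,d\mu\le C_1\mu(R).$$

The rest is a standard stopping argument inside each system $\mathcal D^i$. Start $\mathcal S_i$ with all cubes of a generation whose scale is at least $\beta\ell_j$. Every $R$ with $\tau_R>0$ lies below one of them. Given $R\in\mathcal S_i$, add to $\mathcal S_i$ the maximal cubes $R'<R$ for which
$$\langle|f|\rangle_{R'}>4\langle|f|\rangle_R\qquad\text{or}\qquad\sum_{R'\le R''\le R}\tau_{R''}>4C_1 ,$$
and iterate. By Chebyshev's inequality, the added cubes of each type have total measure at most $\mu(R)/4$. So $\mathcal S_i$ is sparse.

Consider the cubes $R''$ whose minimal ancestor in $\mathcal S_i$ (possibly $R''$ itself) is $R$. Each has $\langle|f|\rangle_{R''}\le4\langle|f|\rangle_R$, and together they satisfy $\sum\tau_{R''}\mathbf 1_{R''}\le4C_1\mathbf 1_R$. Hence
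$$\sum_{R\in\mathcal D^i}\tau_R\langle|f|\rangle_R\mathbf 1_R\le16\,C_1\sum_{R\in\mathcal S_i}\langle|f|\rangle_R\mathbf 1_R .$$
Summing over $i$ proves the theorem. ∎
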